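# The half twist permutes every $p$-cell, and the full twist need not be diagonalizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elias and Hogancamp conjectured that the full twist complex of Soergel bimodules is categorically diagonalizable for every finite Coxeter group. We show that this is false in types $H_3$, $H_4$, $E_7$ and $E_8$. We also prove their companion conjecture on the half twist in all finite types. In every characteristic, we prove the formula conjectured by Elias and Jensen for the action of the half twist on the $p$-canonical basis. The starting point is the positivity argument behind Jensen's star operations for $p$-cells.

## 1. Introduction

### Setting

Let $W$ be a finite Coxeter group with longest element $w_0$, and put $N=\ell(w_0)$. Let $\mathcal C$ be one of the following Hecke categories over a field $k$:

* Soergel bimodules for the reflection representation, with $k=\mathbb R$ or $\mathbb C$;
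* for a Weyl group and any field $k$, the diagrammatic category [EW2] of a root datum satisfying Demazure surjectivity.

We write tensor products by juxtaposition. The indecomposable objects are the shifts $B_w(n)$, $w\in W$. The classes $b_w=[B_w]$ form the Kazhdan–Lusztig basis in characteristic $0$ and the $p$-canonical basis in characteristic $p$.

Write $y\le w$ if a shift of $B_y$ is a summand of $XB_wX'$ for some $X,X'\in\mathcal C$. The equivalence classes of this preorder are the two-sided cells, called *cells* below. The *cell category* of a cell $\lambda$ is
$$\mathcal D_\lambda=\mathcal C_{\le\lambda}/(\text{morphisms factoring through }\mathcal C_{<\lambda}).$$

Let $F\in K^b(\mathcal C)$ be the Rouquier complex of the positive lift of $w_0$, the *half twist*. The *full twist* is $F^2$. A *scalar object* is a finite direct sum of objects $\mathbb 1(m)[n]$.

### The conjectures and previous results

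**Diagonalization.** Elias and Hogancamp conjectured that $F^2$ is categorically diagonalizable for every finite $W$ in characteristic $0$ ([EH1, Conjectures 3.5 and 3.9], [EH2]). This requires maps $\alpha_j:\Sigma_j\to F^2$ from scalar objects such that
$$\operatorname{Cone}(\alpha_1)\cdots\operatorname{Cone}(\alpha_r)\simeq0. \tag{1}$$
A diagonalization expresses $\mathbb 1$ as a finite iterated extension of complexes $P_j\in K^-(\mathcal C)$ with $\operatorname{Cone}(\alpha_j)P_j\simeq 0$. They proved the conjecture in type $A$ [EH2] and stated it as a theorem for dihedral groups [EH1]. Çataltepe [Ca] has taken a first step in type $B$.

**The half twist complex.** They also conjectured the shape of the minimal complex of $FB_w$ in characteristic $0$, and proved this in type $A$ ([EH2]; restated as [EJ, Conjecture 1.16]). Its decategorification is a theorem of Mathas [Mat], extended by Lusztig [Lu2]. For Weyl groups, closely related results in category $\mathcal O$ are due to Mazorchuk [Ma1] and Losev [Lo].

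**Positive characteristic.** Elias and Jensen conjectured a $p$-canonical analogue of Mathas's theorem [EJ, Conjecture 1.5], together with a categorical version. The formula was checked by computer in rank at most $6$, and the categorical version was proved in type $C_2$.

### New results

**Theorem 1.** *Let $W$ have type $H_3$, $H_4$, $E_7$ or $E_8$ with $\operatorname{char}k=0$, or type $E_7$ or $E_8$ with $\operatorname{char}k$ odd. There is a cell $\lambda$ such that $\operatorname{Cone}(\alpha)Y\not\simeq0$ for every map $\alpha:\Sigma\to F^2$ from a scalar object and every nonzero $Y\in K^-(\mathcal D_\lambda)$. Consequently no relation (1) holds, and $F^2$ is not categorically diagonalizable.*

**Theorem 2.** *For any $\mathcal C$ as above and any cell $\lambda$, there are integers $x(\lambda)$ and $c(\lambda)\ge0$, and a permutation $\sigma$ of $\lambda$ that preserves left cells and satisfies $\sigma^2=1$, such that for all $w\in\lambda$*
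$$FB_w\cong B_{\sigma w}(x(\lambda))[-c(\lambda)]\quad\text{in }K^b(\mathcal D_\lambda).$$
*In particular, $H_{w_0}b_w\equiv(-1)^{c(\lambda)}v^{x(\lambda)}b_{\sigma w}$ modulo lower cells.*

**Theorem 3.** *Assume that $\operatorname{char}k=0$, or that $W$ has type $A$. Then $c(\lambda)=\mathbf a(w_0\lambda)$, where $\mathbf a$ is Lusztig's function, and $\mu<\lambda$ implies $c(\mu)<c(\lambda)$. For $w\in\lambda$ and $m\ge1$, the minimal complex of $F^mB_w$ in $K^b(\mathcal C)$ ends in degree $mc(\lambda)$ with the single term $B_{\sigma^mw}(mx(\lambda))$. All its other terms lie in $\mathcal C_{<\lambda}$.*

Theorem 1 disproves the diagonalization conjecture. Theorem 3 proves the half twist conjecture of Elias and Hogancamp. Theorem 2 proves [EJ, Conjecture 1.5] except for its final clause, the strict monotonicity of $c$. In positive characteristic we prove that clause only in type $A$. We do not decide diagonalizability in types $B$, $D$, $F_4$ and $E_6$.

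### Method

To make the star operations work for the $p$-canonical basis, Jensen [J, Proposition 4.5] derives from positivity a system of inequalities between the coefficients attached to two dihedral strings. He then finds that all of them are forced to be equalities. In matrix form his system is $MA\le AM$, where $A$ is the adjacency matrix of a path.

We obtain a system of the same form for a whole cell in any rank, and the Perron–Frobenius theorem forces equality. The resulting $\sigma$ generalizes the star operation of a dihedral group. Perron–Frobenius arguments are also used to force splittings in $2$-representation theory [KMMZ].

Theorem 1 comes from comparing the left and right versions of this operation on morphisms. They differ by the sign twist noticed in [EH3], and we turn that twist into a parity obstruction.

**Remark.** Mazorchuk [Ma2, Theorem B] states a category $\mathcal O$ analogue of the existence of eigenmaps for all Weyl groups. It concerns natural transformations on a derived category rather than chain maps of bimodules, and we do not use it. We expect our obstruction to persist there, so that the exceptional cells of $E_7$ and $E_8$ would have to be excluded, but we do not prove this.

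## 2. Preliminaries

Morphisms have degree zero throughout. We use the following standard facts ([EW2], [JW], [J, §§2–3]).

* The category $\mathcal C$ is Krull–Schmidt with finite-dimensional Hom spaces. The local ring $\operatorname{End}(B_w)$ has residue field $k$, so indecomposables remain indecomposable under field extension.
* The split Grothendieck ring is the Hecke algebra, with $v=[\mathbb 1(1)]$ and $b_s=H_s+v$. The structure constants of the basis $(b_w)$ are invariant under $v\mapsto v^{-1}$.
* Each $B_s$ is self-dual, so every object $X$ has a dual $X^\vee$. By the triangle identities, $X$ is a summand of $XX^\vee X$ and $X^\vee$ is a summand of $X^\vee XX^\vee$.
* If a shift of $B_y$ is a summand of $B_sX$, then $B_sB_y\cong B_y(1)\oplus B_y(-1)$. The same holds on the right.

The complexes $F_s=(B_s\to\mathbb 1(1))$, with $B_s$ in degree $0$, are invertible and satisfy the braid relations ([Ro], [ARV]). The half twist $F$ is their product along a reduced word for $w_0$, and $[F]=H_{w_0}$.

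The category $\mathcal D_\lambda$ is Krull–Schmidt, with indecomposables $B_w(n)$ for $w\in\lambda$. It is a $\mathcal C$-bimodule category, so $K^b(\mathcal C)$ acts on both sides of $K^b(\mathcal D_\lambda)$ and $K^-(\mathcal D_\lambda)$.

A complex over a Krull–Schmidt category is *minimal* if its differentials lie in the radical. Every bounded above complex $Y$ is the direct sum of a contractible complex and a minimal complex $Y_{\min}$, which is unique up to isomorphism. Put
$$P(Y)=\sum_j t^j[Y^j_{\min}].$$
Coefficientwise, $P(Y)\le\sum_jt^j[Y^j]$, with equality exactly when $Y$ is minimal. Also, $P$ is subadditive on distinguished triangles. If $Y$ is minimal with top degree $n$ and $X$ is a nonzero summand of $Y^n$, then the inclusion $X[-n]\to Y$ is not null-homotopic.

**Lemma 4.** $FB_w\cong B_{w_0ww_0}F$ *in $K^b(\mathcal C)$.*

*Proof.* This is well known (compare [EH3]). Let $\Phi=F(-)F^{-1}$ and $s'=w_0sw_0$. The braid relations give $\Phi(F_s)\cong F_{s'}$. The space $\operatorname{Hom}(\mathbb 1(1)[-1],F_s)$ is one-dimensional, and the cone of any nonzero element is $B_s$. Hence $\Phi(B_s)\cong B_{s'}$.

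Thus $\Phi$ sends a Bott–Samelson object for a reduced word of $w$ to one for $w_0ww_0$. The lemma follows by Krull–Schmidt and induction on $\ell(w)$. ∎

## 3. Proof of Theorem 2

Fix $\lambda$, write $\mathcal D=\mathcal D_\lambda$, and put $B=\bigoplus_{z\in W}B_z$. By Lemma 4, $FB\cong BF$.

For $Y\in K^b(\mathcal D)$, let $|Y|\in\mathbb N^\lambda$ be the value of $P(Y)$ at $v=t=1$. Let $A$ and $M$ be the $\lambda\times\lambda$ matrices whose $w$-th columns are $|BB_wB|$ and $|FB_w|$, respectively. Since $\lambda$ is a cell, every entry of $A$ is positive.

**Step 1: inequalities are equalities.** Let $Y_w$ be the minimal complex of $FB_w$ over $\mathcal D$. Then
$$F(BB_wB)\cong BY_wB. \tag{2}$$
Applying $|\cdot|$ to the left side gives the $w$-th column of $MA$. Counting all indecomposable summands in the terms of the right side gives the $w$-th column of $AM$. Therefore $MA\le AM$ entrywise.

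By Perron–Frobenius, there are a row vector $u$ and a column vector $z$, both strictly positive, with $uA=\rho u$ and $Az=\rho z$. Then $u(AM-MA)z=0$, which forces $AM=MA$. Hence the complex $BY_wB$ is minimal. Taking summands, we see that $XY_w$ is minimal for every $X\in\mathcal C$.

**Step 2: $Y_w$ has a single summand.** Let $\mathcal J$ consist of the morphisms $f$ of $\mathcal D$ such that $Xf$ lies in the radical for every $X\in\mathcal C$. This is an ideal contained in the radical, and it is stable under the left action of $\mathcal C$. So $\mathcal E=\mathcal D/\mathcal J$ is a left $\mathcal C$-module category with the same indecomposables as $\mathcal D$.

By Step 1, the differentials of $Y_w$ vanish in $\mathcal E$. Thus $FB_w\cong\bigoplus_jY_w^j[-j]$ in $K^b(\mathcal E)$. But $F$ acts invertibly on $K^b(\mathcal E)$, so this object has the local endomorphism ring $\operatorname{End}_{\mathcal E}(B_w)$. It follows that
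$$Y_w\cong B_{\sigma w}(x_w)[-c_w]$$
for some $\sigma w\in\lambda$ and integers $x_w$ and $c_w\geq 0$. Since $F$ is invertible, $\sigma$ is injective, hence bijective.

**Step 3: the shifts are constant.** Write $[BB_wB]=\sum_{y\in\lambda}m_{y,w}[B_y]$. Each $m_{y,w}$ is nonzero and invariant under $v\mapsto v^{-1}$. Applying $P$ to (2) gives
$$m_{y,w}\,v^{x_y}t^{c_y}=m_{\sigma y,\sigma w}\,v^{x_w}t^{c_w}.$$
So $c_y=c_w$, and symmetry in $v$ gives $x_y=x_w$.

At $v=1$ we have $[F]^2=w_0^2=1$, so $\sigma^2=1$. Finally, $\sigma w$ lies below $w$ in the left preorder by construction. Since $\sigma^2=1$, the two elements lie in the same left cell. ∎

## 4. Proof of Theorem 1

Fix a cell $\lambda$, write $x=x(\lambda)$ and $c=c(\lambda)$, and put
$$T=F(-x)[c]\in K^b(\mathcal C).$$
We identify $\mathcal D=\mathcal D_\lambda$ with its essential image in $K^b(\mathcal D)$. By Theorem 2, $X\mapsto TX$ is an autoequivalence of $\mathcal D$, with $TB_w\cong B_{\sigma w}$ and $TTB_w\cong B_w$. The question is whether a single map $\mathbb 1\to TT$ can induce the latter isomorphisms.

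### 4.1. Connectedness

For an endomorphism $f$ of an indecomposable object, let $r(f)\in k$ be its residue modulo the radical.

**Lemma 5.**

1. *Let $\phi$ be a function on the indecomposables of $\mathcal D$. Suppose that $\phi(X(1))=\phi(X)$ for all $X$, and that $\phi(X)=\phi(Y)$ whenever $\operatorname{Hom}_{\mathcal D}(X,Y)\ne0$. Then $\phi$ is constant.*
2. *Let $\eta$ be a natural endomorphism of a $k$-linear autoequivalence $E$ of $\mathcal D$. If $X$ and $Y$ are indecomposable and $\operatorname{Hom}_{\mathcal D}(X,Y)\neq0$, then $r(\eta_X)=r(\eta_Y)$.*

*Proof.* (1) The cell is connected by pairs $w,y\in\lambda$ such that some $B_y(n)$ is a summand of $B_sB_w$ or of $B_wB_s$. In the first case, adjunction gives
$$0\neq\operatorname{Hom}_{\mathcal D}(B_sB_w,B_y(n))\cong\operatorname{Hom}_{\mathcal D}\big(B_w,\,B_y(n+1)\oplus B_y(n-1)\big).$$
So $\phi(B_w)=\phi(B_y)$. The second case is symmetric.

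(2) Take a nonzero $f:X\to Y$ and put $a=r(\eta_X)$. For large $m$,
$$(\eta_Y-a)^m\circ Ef=Ef\circ(\eta_X-a)^m=0.$$
Since $Ef\ne0$, the map $\eta_Y-a$ is not invertible. ∎

For $\alpha:\mathbb 1\to TT$, let $\alpha^m:\mathbb 1\to T^{2m}$ be its $m$-th tensor power. If $X\in\mathcal D$ is indecomposable, then
$$\text{either $\alpha^mX$ is invertible for all $m$, or $\alpha^mX=0$ for all large $m$.} \tag{3}$$
Indeed, $\alpha^mX$ is the composite of the maps $T^{2j}\alpha X$ for $0\le j<m$. These are maps between objects isomorphic to $X$, and each is invertible exactly when $\alpha X$ is. Since the radical of $\operatorname{End}(X)$ is nilpotent, (3) follows.

**Lemma 6.** *If $\alpha X$ is invertible for one indecomposable $X\in\mathcal D$, then $\alpha X$ and $X\alpha$ are invertible for all $X\in\mathcal D$.*

*Proof.* For a nonzero map $f:X\to Y$ between indecomposables, we have
$$T^{2m}f\circ\alpha^mX=\alpha^mY\circ f.$$
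So $X$ and $Y$ fall in the same case of (3). By Lemma 5(1), $\alpha X$ is invertible for all $X$.

By Lemma 4, $XTT\cong TTX\cong X$ for indecomposable $X$, so the analogue of (3) holds for $X\alpha^m$. Suppose that $X=B_w$ and $X\alpha^m=0$. Put $Z=X^\vee X\in\mathcal C_{\le\lambda}$. Then $X\alpha^mZ$ is zero. It is also invertible, because $\alpha^mZ$ is. So $XZ=0$ in $\mathcal D$. This is impossible, since $X$ is a summand of $XZ$. ∎

### 4.2. Comparing left and right

In §§4.2–4.3 we assume the following.

> **(H)** $\operatorname{char}k\ne2$, and $k$ contains $i=\sqrt{-1}$. The element $w_0$ acts as $-1$ on the realization. The category $\mathcal C$ is a full monoidal subcategory of the graded bimodules over the polynomial ring $R$, whose linear forms have degree $2$.

Our convention is $X(1)^j=X^{j+1}$.

**Lemma 7.** *There are isomorphisms $\gamma_X:TX\to XT$ in $K^b(\mathcal C)$, natural in $X\in\mathcal C$, such that*
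$$\gamma_{X(1)}=i^{-1}\gamma_X(1). \tag{4}$$

*Proof.* It suffices to treat $F$ in place of $T$. Let $R_w$ denote the standard bimodule twisted by $w$. The sequence $0\to R_s(-1)\to B_s\to R(1)\to0$ is exact, and it splits both as left modules and as right modules. Hence $U=H^0(F)$ is isomorphic to $R_{w_0}(-N)$. Since $w_0=-1$, the bimodule $U$ is free on either side on a generator $e$ satisfying
$$ef=(-1)^{\deg f/2}fe=i^{\deg f}fe\qquad(f\in R\text{ homogeneous}).$$
Objects of $\mathcal C$ are free on either side, so $H^0(FX)=U\otimes_RX$ and $H^0(YF)=Y\otimes_RU$.

We claim that
$$H^0:\operatorname{Hom}_{K^b(\mathcal C)}(FX,YF)\longrightarrow\operatorname{Hom}(U\otimes_RX,\,Y\otimes_RU)$$
is bijective and detects isomorphisms. By Lemma 4, we may replace $FX$ by $X'F$ with $X'\in\mathcal C$. Both sides then identify with $\operatorname{Hom}_{\mathcal C}(X',Y)$, because $F$ and $U$ are invertible. This proves the claim.

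Now define
$$g_X:U\otimes_RX\to X\otimes_RU,\qquad e\otimes m\mapsto i^{\deg m}\,m\otimes e.$$
The relation $ef=i^{\deg f}fe$ and the equality $i^{2\deg f}=1$ show that $g_X$ is a bimodule isomorphism. It is natural for maps of degree zero, and $g_{X(1)}=i^{-1}g_X(1)$. Let $\gamma_X$ be its unique lift. Naturality and (4) follow from uniqueness. ∎

The maps $\gamma_X$ descend to natural isomorphisms on $\mathcal D$. They extend uniquely to its essential image in $K^b(\mathcal D)$, where (4) still holds. In particular, $\gamma_{TX}$ is defined for $X\in\mathcal D$.

### 4.3. The parity obstruction

**Proposition 8.** *Assume (H). If there is a map $\alpha:\mathbb 1\to TT$ such that $\alpha X$ is invertible for some indecomposable $X\in\mathcal D$, then $x(\lambda)\equiv N\pmod 2$.*

*Proof.* By Lemma 6, $\alpha X$ and $X\alpha$ are invertible for all $X\in\mathcal D$. From now on $X$ is indecomposable. For parallel isomorphisms $f,g$ between indecomposables, write $f\equiv ag$ if $r(g^{-1}f)=a$. This notation is compatible with composition and with tensoring by $T$ on either side.

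Consider the two pairs of natural isomorphisms
$$\alpha TX,\ T\alpha X:\ TX\to TTTX,\qquad\quad\gamma_{TX},\ T\gamma_X:\ TTX\to TXT.$$
In each pair, the ratio is a natural automorphism whose residue is unchanged when $X$ is replaced by $X(1)$. For the second pair, this holds because both maps acquire the same factor $i^{-1}$. By Lemma 5, there are constants $\omega,\zeta\in k^\times$, independent of $X$, such that
$$\alpha TX\equiv\omega\,T\alpha X,\qquad\gamma_{TX}\equiv\zeta\,T\gamma_X. \tag{5}$$

*First, $\omega^2=1$.* The interchange law gives $\alpha TTX\circ\alpha X=TT\alpha X\circ\alpha X$, so $\alpha TTX=TT\alpha X$. Applying (5) twice gives $\alpha TTX\equiv\omega^2\,TT\alpha X$.

*Second, $\zeta^2=\omega$.* Naturality of $\gamma$ for the map $\alpha X$, followed by the interchange law, gives
$$\gamma_{TTX}\circ T\alpha X=\alpha XT\circ\gamma_X=TT\gamma_X\circ\alpha TX.$$
By (5), the left side is $\equiv\zeta^2\,(TT\gamma_X\circ T\alpha X)$ and the right side is $\equiv\omega\,(TT\gamma_X\circ T\alpha X)$.

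Now define a natural automorphism $\varepsilon$ of the identity functor of $\mathcal D$ by
$$\varepsilon_X:\ X\xrightarrow{\ \alpha X\ }TTX\xrightarrow{\ T\gamma_X\ }TXT\xrightarrow{\ \gamma_XT\ }XTT\xrightarrow{\ (X\alpha)^{-1}\ }X.$$
Compare $\varepsilon_{TX}$ with $T\varepsilon_X$ one arrow at a time. By (5), the four arrows differ by the factors $\omega$, $\zeta$, $\zeta$ and $1$. The product is $\omega\zeta^2=\omega^2=1$. Hence
$$r(\varepsilon_{TX})=r(\varepsilon_X). \tag{6}$$
On the other hand, $\gamma$ occurs twice in $\varepsilon$, so (4) gives
$$r(\varepsilon_{X(1)})=-r(\varepsilon_X). \tag{7}$$

The bimodule $B_w(n)$ is concentrated in degrees congruent to $\ell(w)+n$ modulo $2$. Put $\pi(B_w(n))=(-1)^{\ell(w)+n}$. Nonzero morphisms exist only between indecomposables with the same value of $\pi$. By (7) and Lemma 5, the function $X\mapsto\pi(X)r(\varepsilon_X)$ is a nonzero constant. Since $\operatorname{char}k\neq2$, equation (6) now gives $\pi(TX)=\pi(X)$.

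Both terms of $F_s$ are concentrated in odd internal degrees. So all terms of $T$ are concentrated in internal degrees congruent to $N+x$. Therefore $\pi(TX)=(-1)^{N+x}\pi(X)$, and $N+x$ is even. ∎

### 4.4. Cells of the wrong parity

Let $W$ have type $H_3$, $H_4$, $E_7$ or $E_8$. Then $w_0=-1$, and all simple reflections are conjugate.

Let $\chi$ be an irreducible character of $W$. The central element $H_{w_0}^2$ acts by a scalar on the corresponding simple module of the generic Hecke algebra. This scalar is an eigenvalue on the regular module, so by Theorem 2 it equals $v^{2x(\lambda)}$ for some cell $\lambda$.

On the same simple module, $H_s$ has eigenvalues $v^{-1}$ and $-v$, with multiplicities $(\chi(1)\pm\chi(s))/2$. So $\det H_s=\pm v^{-\chi(s)}$. Taking the determinant of $H_{w_0}^2$ gives
$$x(\lambda)=-N\chi(s)/\chi(1).$$
The character tables [GP] contain the following exceptional characters.

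| $W$ | $N$ | $\chi(1)$ | $\chi(s)$ | $x(\lambda)$ |
|---|---|---|---|---|
| $H_3$ | 15 | 4 | 0 | 0 |
| $H_4$ | 60 | 16 | 4 | $-15$ |
| $E_7$ | 63 | 512 | 0 | 0 |
| $E_8$ | 120 | 4096 | 512 | $-15$ |

In each case $N+x(\lambda)$ is odd. The first row can be checked by hand: $W(H_3)=\mathrm{Alt}_5\times\{\pm1\}$, and the four-dimensional character of $\mathrm{Alt}_5$ vanishes on involutions.

In the situations of Theorem 1, hypothesis (H) holds after adjoining $i$ to $k$. In characteristic $0$, this is the usual description of $\mathcal C$ by Soergel bimodules. In odd characteristic, $W$ acts faithfully on the reduction of its lattice by Minkowski's lemma. For such a realization, Abe [Abe] identifies the diagrammatic category with a full subcategory of graded bimodules.

Invertibility is preserved by field extension. So Proposition 8 and (3) give the following over $k$ itself, for the cell $\lambda$ just found:
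$$\text{for every }\alpha:\mathbb 1\to TT\text{ and every }X\in\mathcal D_\lambda,\quad\alpha^mX=0\text{ for large }m. \tag{8}$$

### 4.5. End of the proof

Suppose that $\alpha:\Sigma\to F^2$ and a nonzero $Y\in K^-(\mathcal D_\lambda)$ satisfy $\operatorname{Cone}(\alpha)Y\simeq0$. Then $\alpha Y$ is invertible. We may take $Y$ to be minimal.

Theorem 2 and subadditivity of $P$ give
$$P(F^{\pm2}Z)\le(v^{2x}t^{2c})^{\pm1}P(Z)$$
for bounded $Z$. The same holds for bounded above $Z$, since the coefficient of each power of $t$ depends on only finitely many terms of $Z$. Using both signs, we get $P(F^2Y)=v^{2x}t^{2c}P(Y)$. Hence
$$P(\Sigma)P(Y)=v^{2x}t^{2c}P(Y).$$
Here $P(Y)$ is a nonzero element of a free module over the domain $\mathbb Z[v^{\pm1}]((t^{-1}))$. It follows that $\Sigma\cong\mathbb 1(2x)[-2c]$. After a shift, $\alpha$ is therefore a map $\mathbb 1\to TT$.

Let $n$ be the top degree of $Y$, and let $\iota:Y^n[-n]\to Y$ be the inclusion, which is nonzero in the homotopy category. By (8), for large $m$,
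$$\alpha^mY\circ\iota=T^{2m}\iota\circ\alpha^mY^n[-n]=0.$$
But $\alpha^mY$ is invertible, a contradiction. This proves the first assertion of Theorem 1.

Take $w\in\lambda$. Applying the cones in (1) to $B_w$ one after another never gives zero, so (1) is impossible. Likewise, if $\operatorname{Cone}(\alpha_j)P_j\simeq0$, then $P_jB_w=0$ in $K^-(\mathcal D_\lambda)$. Since $B_w\ne0$ there, $\mathbb 1$ is not a finite iterated extension of such complexes $P_j$. ∎

## 5. Proof of Theorem 3

### The value of $c$ in characteristic zero

Let $h_{y,w}$ be the coefficient of $H_y$ in $b_w$. We use the following published results, valid for all finite Coxeter groups.

* The minimal complex of $F$ has in degree $j$ only summands of the form $B_z(j)$ [EW1, Theorem 6.9].
* The inversion formula gives $H_{w_0}=\sum_z(-1)^{\ell(w_0z)}h_{1,w_0z}\,b_z$ [KL, Theorem 3.1].
* We have $h_{1,y}\in v^{\mathbf a(y)}\mathbb Z[v]$, and $\mu<\lambda$ implies $\mathbf a(\mu)>\mathbf a(\lambda)$. The coefficient of $b_y$ in $b_zb_w$ involves only powers $v^j$ with $|j|\le\mathbf a(y)$. Multiplication by $w_0$ reverses the cell order. See [Lu1, Chapters 11 and 13–15], with positivity supplied by [EW1].
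* We have $x(\lambda)=\mathbf a(w_0\lambda)-\mathbf a(\lambda)$ ([Mat], [Lu2]; see [EJ, §1.1] for this normalization).

Let $w\in\lambda$, and write $x=x(\lambda)$ and $c=c(\lambda)$. By Theorem 2, $B_{\sigma w}(x)$ is a summand of $B_z(c)B_w$ for some summand $B_z(c)$ of $F_{\min}^c$.

The first two facts show that $v^c$ occurs in $h_{1,w_0z}$. Since $\sigma w\le z$, we obtain
$$c\ge\mathbf a(w_0z)\ge\mathbf a(w_0\lambda).$$
Also, $v^{x-c}$ occurs in the coefficient of $b_{\sigma w}$ in $b_zb_w$. Therefore
$$c\le x+\mathbf a(\lambda)=\mathbf a(w_0\lambda).$$
Thus $c(\lambda)=\mathbf a(w_0\lambda)$, which is strictly increasing in $\lambda$.

### The value of $c$ in type $A$, characteristic $p$

We may take $k=\mathbb F_p$. Jensen [J, Theorem 4.33 and its proof] shows three things in type $A$:

* the $p$-cells are the Kazhdan–Lusztig cells;
* the relation $\mu\le\lambda$ in characteristic $p$ implies the same relation in characteristic $0$;
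* the $p$-canonical element $b_y$ is a combination of Kazhdan–Lusztig elements in cells at or below that of $y$.

The Hecke category over $\mathbb Z_p$ is Krull–Schmidt, and its indecomposables $\widetilde B_y$ reduce to the $B_y$ [JW, §4]. Let $Y$ be the minimal complex of $F\widetilde B_w$, where $w\in\lambda$. An endomorphism that is invertible modulo $p$ is invertible, so the reduction of $Y$ is minimal. By Theorem 2, all terms of $Y$ outside degree $c(\lambda)$ belong to lower $p$-cells.

Extend scalars to $\mathbb Q_p$. By Jensen's results, those terms vanish in the characteristic zero category $\mathcal D_\lambda$, while $\widetilde B_w\otimes\mathbb Q_p$ is a nonzero object of it. So $F$ shifts this object into degree $c(\lambda)$. Hence $c(\lambda)$ equals its characteristic zero value $\mathbf a(w_0\lambda)$, and it is again strictly increasing.

### The minimal complex

This last step works in any characteristic in which $c$ is strictly increasing. Fix $m\ge1$ and induct on the cell order.

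Let $Y$ be the minimal complex of $F^mB_w$ over $\mathcal C$, where $w\in\lambda$. Its terms lie in $\mathcal C_{\le\lambda}$, and its image over $\mathcal D_\lambda$ is minimal. By Theorem 2, $Y$ has exactly one indecomposable summand in the cell $\lambda$, namely $B_{\sigma^mw}(mx(\lambda))$ in degree $mc(\lambda)$.

Let $n\ge mc(\lambda)$ be the top degree of $Y$. Suppose that $Y^n$ has an indecomposable summand $X\in\mathcal C_{<\lambda}$. Then
$$0\ne\operatorname{Hom}(X[-n],F^mB_w)\cong\operatorname{Hom}(\mathbb 1[-n],F^mB_wX^\vee).$$
The object $X^\vee$ lies in the same cell as $X$, so $B_wX^\vee\in\mathcal C_{<\lambda}$. By induction and strict monotonicity, $F^mB_wX^\vee$ is homotopy equivalent to a complex in degrees less than $mc(\lambda)\le n$. So the right side vanishes, a contradiction.

Hence $n=mc(\lambda)$ and $Y^n=B_{\sigma^mw}(mx(\lambda))$. ∎
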